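# Explicit optimal non-adaptive coin weighing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among $n$ coins, at most $k$ are counterfeit, and a spring scale reports the total weight of any subset. Random coding shows that $O(k\log n/\log k)$ weighings, fixed in advance, determine the counterfeit coins. The known explicit schemes use order $k\log n$. We give a deterministic scheme with $O(k\log n/\log k)$ weighings and a decoder that runs in time $\mathrm{poly}(k,\log n)$ and is correct on every input. For coins of arbitrary weights, the number of weighings is optimal up to a constant for all $k$ and $n$. For counterfeit coins of equal weight, it is optimal whenever $k\le n^{1-\varepsilon}$. We also obtain explicit binary $B_h$ codes of rate $\Omega(\log h/h)$.

## 1. The problem and the results

Logarithms are to base 2. A vector is *$k$-sparse* if it has at most $k$ nonzero entries.

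Let $x_i$ be the amount by which coin $i$ differs from the known genuine weight. A non-adaptive scheme with $m$ weighings is a matrix $M\in\{0,1\}^{m\times n}$. The task is to recover every $k$-sparse $x$ from $Mx$. There are two classical versions.

* **Equal weights:** $x\in\{0,1\}^n$, with $2\le k\le n/2$. This is also called quantitative group testing. Since $(k+1)^m\ge\binom nk$, every scheme has $m=\Omega(m^*)$, where
$$m^*=\frac{k\log(n/k)}{\log k}.$$
* **Arbitrary weights:** $x\in\mathbb R^n$. Here $m\ge k$ is also necessary. Together with the counting bound, this gives $m=\Omega(k\log n/\log k)$.

### Previous results

* With no bound on $k$, the equal-weight problem needs $(2+o(1))n/\log n$ weighings [ER]. Lindström [L65] and Cantor and Mills [CM] attained this explicitly.
* For equal weights, schemes with $O(m^*)$ weighings exist by the probabilistic method. See D'yachkov and Rykov [DR] for fixed $k$, and Grebinski and Kucherov [GK] in general. These proofs give no efficient decoder.
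* For arbitrary weights, Bshouty and Mazzawi [BM] proved that schemes with $O(k\log n/\log k)$ weighings exist. Their deterministic construction takes subexponential time.
* The best explicit non-adaptive schemes in the sparse range use order $k\log n$ weighings. They come from Bose–Chowla sets (Lindström [L75]) or from BCH parity checks.
* The optimal order has been reached in polynomial time after relaxing the problem. Bshouty's algorithm [Bsh] is adaptive. The random scheme of Hahn-Klimroth and Müller [HM] is non-adaptive, but it recovers a *random* input with high probability, for $k=n^\theta$.

For $k=n^\theta$, for example, the optimum is $\Theta(k)$ while explicit schemes use $\Theta(k\log k)$. To my knowledge, no non-adaptive scheme of optimal size in this range, even a random one, was known to have a polynomial-time decoder for all inputs.

### New results

**Theorem 1.** For all $2\le k\le n$ there is a matrix $M\in\{0,1\}^{m\times n}$ with $m=O(k\log n/\log k)$ and the following properties.

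1. A deterministic algorithm computes column $i$ from $(n,k,i)$ in time $\mathrm{poly}(k,\log n)$.
2. Every set of at most $2k$ columns is linearly independent over $\mathbb R$. Thus $Mx$ determines every $k$-sparse real $x$.
3. A deterministic algorithm recovers every $k$-sparse $x\in\mathbb Q^n$ from $Mx$, in time polynomial in $k$, $\log n$ and the bit length of the entries of $x$.

This settles the explicit construction problem for arbitrary weights. It also settles the equal-weight problem for $k\le n^{1-\varepsilon}$, for each fixed $\varepsilon>0$.

A binary *$B_h$ code* is a subset of $\{0,1\}^m$ in which distinct multisets of $h$ words have distinct integer sums. Its rate is $m^{-1}\log(\text{size})$. The optimal asymptotic rate is $\Theta(\log h/h)$, previously attained by random coding [DR, Gu]. The classical explicit codes have rate $1/h$. Taking $k=h$ in Theorem 1 gives the following.

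**Corollary 2.** There is an absolute constant $C$ such that, for all $h\ge2$ and $m\ge Ch$, there is a binary $B_h$ code of length $m$ and rate $\Omega(\log h/h)$. It has deterministic encoding and decoding in time $\mathrm{poly}(m)$.

For equal weights and $k=n^{1-o(1)}$, the optimum $m^*$ is $o(k)$, so Theorem 1 is not tight. The next theorem covers this range.

**Theorem 3.** For equal weights and all $2\le k\le n/2$, the following hold.

* **(a)** A randomized $\mathrm{poly}(n)$-time algorithm builds a scheme with $O(m^*)$ weighings. With probability at least $1-1/k$, a deterministic $\mathrm{poly}(n)$-time decoder for this scheme is correct on all inputs simultaneously.
* **(b)** A scheme with $O(m^*\sqrt{\log k})$ weighings can be built and decoded deterministically in time $\mathrm{poly}(n)$.

Two limitations remain. I do not obtain a deterministic $O(m^*)$ construction for equal weights when $n/k\to\infty$ and $n/k=k^{o(1)}$. Also, the constant in Theorem 1 is very large, so the improvement is asymptotic.

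### The idea

Our first ingredient resembles the bit-mixing coding of Bondorf, Chen, Scarlett, Yu and Zhao [BCSYZ], which removes a factor $\log k$ in sublinear-time Boolean group testing. In that scheme, many items share a small family of *masking strings* with few collisions. Each item writes its payload on the ones of its mask. A separate batch of tests locates the collisions, which are then repaired at constant-factor cost.

In our setting, the scale adds. The payload is an integer written in unary on a mask. A separate batch of weighings records the collisions, so that they can be subtracted exactly. As a result, integer coefficients of size $k^{\Omega(1)}$ cost only a constant factor in weighings, whereas binary expansion costs a factor $\log k$ (Section 2).

This works only for matrices with sparse columns. Sections 3 and 4 supply the second ingredient: a Reed–Solomon syndrome can be computed from such matrices with constant-factor overhead.

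## 2. The mixing lemma

**Lemma 4.** Let $A$ be an $R\times n$ matrix of nonnegative integers whose column sums are at most an integer $W\ge1$. Then $A=TM$, where $M$ is a 0/1 matrix with $O(R+W^4)$ rows and $T$ is an integer matrix depending only on $R$ and $W$. The matrix $T$ is computable in time $\mathrm{poly}(R,W)$. So is each column of $M$, given the corresponding column of $A$.

*Proof.* Let $q$ be the least prime with $q\ge\max(\sqrt R,W^2)$. The masks are the $q^2$ non-vertical lines of $\mathbb F_q^2$, as in [KS]. Each has $q$ points, and two of them share at most one point. Pad $A$ with zero rows and index its rows by these lines.

Fix a column $(a_\ell)$ of $A$. Call $\ell$ *used* if $a_\ell>0$. There are at most $W$ used lines. We construct $P\subseteq\mathbb F_q^2$ such that
$$|P\cap\ell|=a_\ell\ \text{ for used }\ell,\qquad |P\cap\ell|\le2\ \text{ for unused }\ell. \tag{1}$$

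For each used line $\ell$, add $a_\ell$ of its points to $P$, one at a time. Each new point must avoid:

* the at most $W-1$ points already chosen;
* the at most $W-1$ other used lines;
* the at most $\binom{W-1}{2}$ unused lines that already contain two chosen points.

Each of these obstacles excludes at most one point of $\ell$. Their number is at most $(W-1)(W+2)/2<W^2\le q$, so a choice always exists. The resulting set satisfies (1).

The column of $M$ has $3q^2$ entries. The first $q^2$ are the indicator vector of $P$. The others record collisions: for each line $\ell$, put
$$u_\ell=\mathbf 1[\ell\text{ is unused and }|P\cap\ell|\ge1],\qquad v_\ell=\mathbf 1[\ell\text{ is unused and }|P\cap\ell|=2].$$
By (1), every line $\ell$ satisfies
$$a_\ell=\sum_{z\in\ell}\mathbf 1_P(z)-u_\ell-v_\ell .$$
This linear formula is the same for all columns, and it defines $T$. ∎

## 3. Sparse formulas for monomials

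Fix an integer constant $r\ge3$. Implied constants in this section and the next may depend on $r$. Put
$$h=\lceil(2k)^{1/r}\rceil,\qquad t=rh,$$
and choose a prime $p$ with $5t\le p\le10t$. Then $p>30$ and $p=\Theta(k^{1/r})$.

We use two standard facts about a finite field $K$ of characteristic $p$.

* **(F1)** One can construct $K$, its subfields and their generators deterministically in time $\mathrm{poly}(p,\log|K|)$. Roots of polynomials over $K$ can be found deterministically in time polynomial in $p$, $\log|K|$ and the degree [Sho, Ber].
* **(F2)** Let $\alpha_1,\alpha_2,\dots$ be distinct nonzero elements of $K$, and let $x$ be a $k$-sparse vector over $\mathbb F_p$. From the sums $\sum_i x_i\alpha_i^j$ for $0\le j<2k$, one can find all pairs $(\alpha_i,x_i)$ with $x_i\ne0$ deterministically in time $\mathrm{poly}(k,p,\log|K|)$. This is Reed–Solomon syndrome decoding, with (F1) used for root finding.

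Let $E=\{0,\dots,h-1\}^r$. For $a=(a_0,\dots,a_r)\in K^{r+1}$ and $e\in E$, define
$$V_e(a)=a_0a_1^{e_1}\cdots a_r^{e_r}.$$
This monomial has total degree at most $t$ and is linear in $a_0$.

**Definition.** Let $F$ be a subfield of $K$. A *$(B,H)$-descent from $K$ to $F$* consists of elements $w_b\in K$ and maps $\varphi_{b,y}:K^{r+1}\to F^{r+1}$ such that
$$V_e(a)=\sum_{b=1}^Bw_b\sum_{y=1}^HV_e(\varphi_{b,y}(a))\qquad\text{for all }a\in K^{r+1},\ e\in E. \tag{2}$$
We require the $w_b$ and the maps to be computable deterministically in time $\mathrm{poly}(p,\log|K|)$.

Adding zero terms increases $B$ or $H$. Descents also compose. By substitution in (2), a $(B,H)$-descent from $K$ to $F$ and a $(B',H')$-descent from $F$ to $F'$ give a $(BB',HH')$-descent from $K$ to $F'$.

Our goal is a descent to $\mathbb F_p$ with $B=O([K:\mathbb F_p])$ and $H\le p^5$. The parameter $B$ will control the number of rows, and $H$ the column sparsity.

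### 3.1 Extensions of small degree

The next lemma is the curve restriction used by Bhargava, Ghosh, Kumar and Mohapatra [BGKM] for multipoint evaluation.

**Lemma 5.** If $[K:F]=u\le p$ and $|F|\ge tu$, there is a $(u,tu)$-descent from $K$ to $F$.

*Proof.* Write $K=F(\theta)$. Write $a_i=f_i(\theta)$, where $f_i\in F[Z]$ has degree less than $u$. Fix $Y\subseteq F$ with $|Y|=tu$.

Lagrange interpolation gives $\lambda_y\in K$ such that $g(\theta)=\sum_{y\in Y}\lambda_yg(y)$ whenever $\deg g<tu$. Expand $\lambda_y=\sum_{b=1}^u\lambda_{b,y}\theta^{b-1}$ with $\lambda_{b,y}\in F$.

Apply the interpolation formula to $g=V_e(f_0,\dots,f_r)$. This gives (2) with $w_b=\theta^{b-1}$ and
$$\varphi_{b,y}(a)=(\lambda_{b,y}f_0(y),f_1(y),\dots,f_r(y)).\qquad∎$$

### 3.2 Extensions of large degree

This subsection is needed only when $\log n\ge k^{\Omega(1)}$. In particular, the case $k=n^\theta$ does not use it for large $n$.

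Let $F=\mathbb F_{p^2}$. The Garcia–Stichtenoth tower consists of the function fields $\mathcal F_j=F(X_1,\dots,X_j)$, where
$$X_{i+1}^p+X_{i+1}=\frac{X_i^p}{X_i^{p-1}+1}. \tag{3}$$
We use the following published facts. The first two are from [GS]. The third is from [SAKSD]; see also [GX, §6].

* **(T1)** The field $\mathcal F_j$ has constant field $F$ and genus less than $p^j$, and $[\mathcal F_{j+1}:\mathcal F_j]=p$. The pole of $X_1$ is totally ramified throughout the tower. Write $\mathcal L_j(\nu)$ for the space of functions in $\mathcal F_j$ with a pole of order at most $\nu$ at this place and no other pole.
* **(T2)** The solutions of (3) in $F^j$ with $X_1^p+X_1\ne0$ give $p^j(p-1)$ rational places of $\mathcal F_j$, which we call *split points*. At these points every $X_i^p+X_i$ is nonzero. Each split point of $\mathcal F_j$ lies below exactly $p$ split points of $\mathcal F_{j+1}$.
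* **(T3)** A basis of $\mathcal L_j(\nu)$ is computable deterministically in time $\mathrm{poly}(p^j,\nu)$. Its elements are explicit rational expressions in $X_1,\dots,X_j$. Their denominators are products of factors $X_i$ and $X_i^{p-1}+1$.

Fix an odd integer $\sigma$ with $p/8\le\sigma\le p/4$.

**Lemma 6.** If $[K:F]=d=\sigma p^j$ with $j\ge1$, there is an $(8d,p)$-descent from $K$ to $F$.

Multiplying by interpolation on a curve is due to Chudnovsky and Chudnovsky [CC]. Cohen, Doron and Goldgraber [CDG] also construct explicit places of large degree in this tower. Here we use two consecutive levels of the tower to group the evaluation points, which makes $H$ independent of $d$.

*Proof.* **Step 1: a place with residue field $K$.** The field $K$ contains $\mathbb F_{p^d}$. Let $\theta_1$ generate $\mathbb F_{p^d}$ over $\mathbb F_p$. Since $d$ is odd, $F(\theta_1)=K$.

The $\mathbb F_p$-linear map $z\mapsto z^p+z$ is a bijection of $\mathbb F_{p^d}$. Indeed, $z^p=-z$ implies $z=z^{p^d}=(-1)^dz=-z$, so $z=0$. It follows that $z^{p-1}+1$ never vanishes on $\mathbb F_{p^d}$.

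By linear algebra we can therefore extend $\theta_1$ to a solution $(\theta_1,\dots,\theta_{j+1})$ of (3) in $\mathbb F_{p^d}$. All the $\theta_i$ are nonzero, by induction.

Let $Q_1$ be the place $X_1=\theta_1$ of $\mathcal F_1$. Its residue field is $K$. Suppose that $Q_i$ has residue field $K$ and that $X_l(Q_i)=\theta_l$ for $l\le i$. The minimal polynomial (3) of $X_{i+1}$ reduces at $Q_i$ to a separable polynomial with the root $\theta_{i+1}\in K$. Kummer's theorem [Sti, Theorem 3.3.7] gives a place $Q_{i+1}$ above $Q_i$, with residue field $K$ and $X_{i+1}(Q_{i+1})=\theta_{i+1}$.

The denominators in (T3) vanish neither at these places nor at split points. So we can evaluate the basis functions at all of them by substitution.

**Step 2: lifting field elements to functions.** The evaluation maps
$$\mathcal L_j(2p^j+d)\to K\ \text{ at }Q_j,\qquad \mathcal L_{j+1}(3p^{j+1})\to K\ \text{ at }Q_{j+1}$$
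are onto. In each case, the allowed pole order minus $d$ is at least twice the genus, so Riemann–Roch shows that the kernel has codimension $d$.

Choose $F$-linear right inverses, written $c\mapsto\hat c$ for the first map and $a\mapsto\tilde a$ for the second.

**Step 3: interpolation.** Let $N=p^{j+1}(p-1)$, the number of split points of $\mathcal F_{j+1}$. A nonzero function in $\mathcal L_{j+1}(N-1)$ has fewer than $N$ zeros. Hence evaluation at the split points is injective on this space. Writing $\mathrm{Tr}$ for the trace from $K$ to $F$, we can therefore find $\lambda_y\in F$ such that
$$\mathrm{Tr}\big(g(Q_{j+1})\big)=\sum_y\lambda_y\,g(y)\qquad\text{for all }g\in\mathcal L_{j+1}(N-1), \tag{4}$$
where $y$ ranges over the split points of $\mathcal F_{j+1}$.

For $c\in K$, consider $g=\hat c\cdot V_e(\tilde a_0,\dots,\tilde a_r)$. Its pole order in $\mathcal F_{j+1}$ is at most
$$p(2p^j+d)+3tp^{j+1}\le p^{j+1}\Big(2+\frac p4+\frac{3p}5\Big)<N,$$
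because $p>20$. So (4) applies to $g$.

Group the points $y$ by the split point $b$ of $\mathcal F_j$ below them. The function $\hat c$ is constant on each group. Put
$$\varphi_{b,y}(a)=(\lambda_y\tilde a_0(y),\tilde a_1(y),\dots,\tilde a_r(y)).$$
Then (4) becomes
$$\mathrm{Tr}\big(cV_e(a)\big)=\sum_b\hat c(b)\sum_{y\text{ above }b}V_e(\varphi_{b,y}(a)).$$

The map $c\mapsto\hat c(b)$ is $F$-linear, so $\hat c(b)=\mathrm{Tr}(cw_b)$ for a unique $w_b\in K$. The inner sums lie in $F$, and the identity holds for every $c$. Nondegeneracy of the trace form now gives (2).

There are $p^j(p-1)\le8d$ groups, each of size $p$. All the data are obtained from (T3) by linear algebra in dimension $O(pd)$. ∎

### 3.3 Descent to the prime field

**Lemma 7.** For every integer $D\ge1$, there is a field $K$ with $p^{2D}\le|K|\le p^{4D}$ and a $(32D,p^5)$-descent from $K$ to $\mathbb F_p$.

*Proof.* Let $d$ be the largest term of the sequence $1,\sigma,\sigma p,\sigma p^2,\dots$ that is at most $D$. Let $u=\lceil D/d\rceil$. Consecutive terms have ratio at most $p$, so $u\le p$. Also $D\le ud\le2D$.

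Take fields
$$K\supseteq K_1\supseteq\mathbb F_{p^2}\supset\mathbb F_p$$
with successive degrees $u$, $d$ and $2$.

* The first step has a $(u,p^2)$-descent by Lemma 5, since $tu\le p^2\le|K_1|$.
* The second step has an $(8d,p^2)$-descent. Use Lemma 5 if $d\in\{1,\sigma\}$, and Lemma 6 otherwise.
* The third step has a $(2,p)$-descent by Lemma 5, since $2t\le p$.

Composing them gives $B=16ud\le32D$ and $H=p^5$. ∎

## 4. Proof of Theorem 1

**Proposition 8.** Fix $r\ge3$ and let $2\le k\le n$. There are $B=O(\log n/\log k)$ nonnegative integer matrices $A_1,\dots,A_B$, each with $n$ columns, $O(k)$ rows and column sums $O(k^{6/r})$. The matrix $A$ obtained by stacking them has properties 1–3 of Theorem 1.

*Proof.* **Construction.** Let $D$ be the least integer with $p^D>n$. Then $D=O(\log n/\log k)$. Take the field $K$ and the descent of Lemma 7, with $B=32D$.

Fix a basis of $K$ over $\mathbb F_p$. For $1\le i\le n$, let $\alpha_i\in K$ have the base-$p$ digits of $i$ as its coordinates. These elements are distinct and nonzero. Following the Parvaresh–Vardy substitution [PV], put
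$$a^{(i)}=(1,\alpha_i,\alpha_i^h,\dots,\alpha_i^{h^{r-1}}).$$
Then $V_e(a^{(i)})=\alpha_i^{j(e)}$, where $j(e)=e_1+e_2h+\dots+e_rh^{r-1}$. Since $h^r\ge2k$, the exponents $j(e)$ include $0,\dots,2k-1$.

Write $\varphi_{b,y}(a^{(i)})=(\mu_{b,y,i},z_{b,y,i})\in\mathbb F_p\times\mathbb F_p^r$. The rows of $A_b$ are indexed by $z\in\mathbb F_p^r$. Define $A_b[z,i]\in\{0,\dots,p-1\}$ by
$$A_b[z,i]\equiv\sum_{y:\ z_{b,y,i}=z}\mu_{b,y,i}\pmod p.$$

The matrix $A_b$ has $p^r=O(k)$ rows. Each column has at most $p^5$ nonzero entries, so its sum is at most $p^6=O(k^{6/r})$. Property 1 holds because the descent is efficiently computable.

**Decoding modulo $p$.** By (2), every $x\in\mathbb F_p^n$ satisfies
$$\sum_ix_i\alpha_i^{j(e)}=\sum_{b=1}^Bw_b\sum_{z\in\mathbb F_p^r}z_1^{e_1}\cdots z_r^{e_r}\,(A_bx)_z .$$
So $Ax\bmod p$ gives the first $2k$ power sums. By (F2), we recover any $k$-sparse $x\in\mathbb F_p^n$ in time $\mathrm{poly}(k,\log n)$.

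**Property 2.** Every $2k$-sparse vector is a difference of two $k$-sparse vectors. Hence any set of at most $2k$ columns of $A$ is independent modulo $p$. Such a set has a maximal minor that is nonzero modulo $p$. That minor is a nonzero integer, so the columns are independent over $\mathbb R$.

**Property 3.** Let $x$ be rational and $k$-sparse. After scaling, assume that $v=Ax$ is an integer vector.

No entry of $x$ has a denominator divisible by $p$. Otherwise, take the least $\nu\ge1$ for which $p^\nu x$ has no such denominator. Its reduction modulo $p$ would be a nonzero $k$-sparse vector in the kernel of $A$, which is impossible.

Put $x^{(0)}=x$ and $v^{(0)}=v$. Given $v^{(l)}=Ax^{(l)}$, decode $x^{(l)}\bmod p$ and represent it by $\xi^{(l)}\in\{0,\dots,p-1\}^n$. Compute
$$v^{(l+1)}=(v^{(l)}-A\xi^{(l)})/p.$$
This integer vector equals $Ax^{(l+1)}$, where $x^{(l+1)}=(x^{(l)}-\xi^{(l)})/p$. The support of $x^{(l+1)}$ is contained in that of $x$, and its denominators are prime to $p$. So the process can continue.

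Each index $i$ with $x_i\ne0$ first appears when $l$ equals the $p$-adic valuation of $x_i$. This valuation is at most the bit length of $x_i$.

After each round, test whether $v$ lies in the rational span of the columns found so far. Once it does, solve the linear system. By property 2, the solution is $x$. ∎

*Proof of Theorem 1.* Take $r=24$ in Proposition 8. Each $A_b$ has $R=O(k)$ rows and column sums at most $W=O(k^{1/4})$. Lemma 4 gives $A_b=TM_b$, where $M_b$ is a 0/1 matrix with $O(R+W^4)=O(k)$ rows.

Stack the $M_b$ to obtain $M$. It has $O(Bk)=O(k\log n/\log k)$ rows. Its columns are efficiently computable from those of $A$, and $Ax$ is an efficiently computable linear function of $Mx$. So $M$ inherits properties 1–3. ∎

## 5. Proof of Theorem 3

### Part (a)

If $n>k^2$, use Theorem 1. Assume from now on that $2k\le n\le k^2$.

**Masks.** Let $\eta=1/20$ and $w=20(\lceil\ln(n/k)\rceil+2)$. Give each coin an independent random mask of the form used in [BCSYZ]. It consists of $w$ segments of length $300k$, each with a single one in an independent uniform position. Let $G$ be the matrix whose columns are these masks.

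For a set $U$ of coins, say that a one in a mask of $U$ *collides* if another mask of $U$ has a one in the same position. We claim that with probability at least $1-1/k$,
$$\text{every set }U\text{ with }|U|\le2k\text{ has at most }2\eta w|U|\text{ colliding ones.} \tag{5}$$

Let $|U|=s$, and expose its $ws$ ones in order. Each repeats an earlier position with conditional probability at most $s/(300k)$. The number of colliding ones is at most twice the number of repeats. The probability of at least $\eta ws$ repeats is at most
$$\binom{ws}{\eta ws}\Big(\frac s{300k}\Big)^{\eta ws}\le\Big(\frac{s}{2\mathrm ek}\Big)^{\eta ws}.$$

There are at most $(\mathrm en/s)^s$ sets of size $s$. We have $s/(2\mathrm ek)\le1/\mathrm e$ and $\eta w\ge\ln(n/k)+2$. So (5) fails with probability at most
$$\sum_{s=1}^{2k}\Big(\frac s{4\mathrm ek}\Big)^s\le\frac1{4\mathrm ek}\sum_{s\ge1}s(2\mathrm e)^{1-s}\le\frac1k .$$
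Assume that (5) holds.

**Weighings.** Let $b=1+\lfloor\frac18\log_{83}k\rfloor$. Split the rows of $G$ into groups of $b$, padding with zero rows. Replace each group $g_0,\dots,g_{b-1}$ by the single row $\sum_i83^ig_i$.

The resulting matrix $A$ has $O(kw/b)=O(m^*)$ rows. Its column sums are at most $wk^{1/8}$, where $w=O(\log k)$. Lemma 4 implements it with $O(m^*+k^{1/2}\log^4k)=O(m^*)$ weighings.

**Reading the packed values.** Let $v$ be an integer vector and let $z=Gv$. From $Av$ we compute an estimate $\hat z$ of $z$. For each packed value, take its lowest $b$ digits in base 83, using the digits $-41,\dots,41$.

Within a group there are integer carries $c_0=0,c_1,\dots,c_b$ with
$$z_i+c_i=\hat z_i+83c_{i+1}.$$
This implies $42|c_{i+1}|\le|z_i|+|c_i|$. Summing over all positions gives $\sum|c_i|\le\|z\|_1/41$. Position $i$ is misread only if $c_i\ne0$ or $c_{i+1}\neq0$. Therefore
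$$\hat z\text{ differs from }z\text{ in at most }2\|z\|_1/41\le\eta\|z\|_1\text{ positions.} \tag{6}$$

**Decoding.** We use parallel bit flipping, as in [SS]. Start with $\hat x=0$. In each round, compute $Av$ for $v=x-\hat x$, and read $\hat z$. Flip $\hat x_i$ if $\hat z$ is nonzero at more than half of the ones of mask $i$.

Let $S$ be the support of $v$, and suppose that $1\le s=|S|\le k$. Let $J$ be the set of flipped indices. Choose $J'\subseteq J\setminus S$ of size $\min(s,|J\setminus S|)$, and put $U=S\cup J'$.

Call a one in a mask of $U$ *bad* if it collides or if its position is misread. By (5), at most $4\eta ws$ ones collide. The non-colliding ones occupy distinct positions. Since $\|z\|_1\le ws$, (6) shows that at most $\eta ws$ of them are misread. So at most $5\eta ws=ws/4$ ones are bad.

At a one of mask $i$ that is not bad, $\hat z$ equals $v_i$. Thus every index in $(S\setminus J)\cup J'$ has at least $w/2$ bad ones. Hence
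$$|S\setminus J|+|J'|\le s/2.$$
In particular $|J'|<s$, so $J'=J\setminus S$. The new error set $S\mathbin\triangle J$ therefore has size at most $s/2$.

If $s=0$, nothing is flipped. So $\hat x=x$ after $\lfloor\log k\rfloor+1$ rounds. ∎

### Part (b)

Put $L=\log(n/k)\ge1$. Theorem 1 uses $O((1+\log k/L)\,m^*)$ weighings. This suffices if $L\ge\sqrt{\log k}$ or if $k$ is bounded. So assume that $L<\sqrt{\log k}$ and that $k$ is large.

As in [BCSYZ], a first batch tells us which payloads cannot yet be read, and a second batch recovers them by coding.

**First batch.** Let $\rho=\lceil n/k\rceil$, $\lambda=\lceil\log k\rceil$ and $\Delta=\rho\lambda$. Then $\Delta=2^{O(\sqrt{\log k})}$. Split the coins into at most $2k/\lambda$ blocks of size at most $\Delta$. Weigh each block to learn its *load*, the number of counterfeit coins in it.

**Second batch.** Choose a prime $q\in(\Delta,2\Delta]$. Number the coins of a block $1,2,\dots$, and define for that block the integers
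$$S_e=\sum_ix_i\,(i^e\bmod q),\qquad e=0,1,2,\dots$$
Each is less than $Z=2\Delta^2$. By (F2) over $\mathbb F_q$, a block of load at most $c$ can be decoded from $S_0,\dots,S_{2c-1}$.

Let $b=\lfloor\log k/(16\log Z)\rfloor$. Then $b=\Omega(\sqrt{\log k})$, $1\le b\le\lambda$ and $Z^b\le k^{1/16}$.

For $j=0,\dots,\lceil\log\rho\rceil$, put $c_j=2^j\lambda\le2\Delta$. In every block, pack $S_0,\dots,S_{2c_j-1}$ into integers with $b$ base-$Z$ digits each. This defines a vector $P_jx$ with at most $3c_j/b$ entries per block. The nonnegative integer matrix $P_j$ has at most $k^2$ rows, and its column sums are at most $6\Delta Z^b\le k^{1/8}$. Pad it to $k^2$ rows.

Let $A$ be the matrix of Proposition 8 for $r=96$, length $k^2$ and sparsity $\lceil6k/b\rceil$. Here $B=O(1)$, so $A$ has $O(k/b)$ rows and column sums $O(k^{1/16})$.

The product $AP_j$ has column sums $O(k^{3/16})$. Lemma 4 implements it with $O(k/b+k^{3/4})=O(k/b)$ weighings. We do this for every $j$. Including the first batch, the total is
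$$O(Lk/b)=O(m^*\sqrt{\log k}).$$

**Decoding.** Process $j$ in increasing order. Stage $j$ decodes all remaining blocks of load at most $c_j$.

At the start of stage $j$, at most $2k/c_j$ blocks remain. For $j=0$, this is the bound on the number of blocks. For $j\ge1$, it holds because each remaining block has load greater than $c_j/2$.

Subtract the contribution of the decoded blocks from $AP_jx$. The remaining part of $P_jx$ has at most $(2k/c_j)(3c_j/b)=6k/b$ nonzero entries, so Proposition 8 recovers it. Unpack its digits and decode the blocks of load at most $c_j$, which the first batch identifies.

The last $c_j$ is at least $\Delta$, so every block is eventually decoded. ∎
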